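\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbb R}}
\def\ep{\varepsilon}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Smooth closing lemmas for minimal surfaces and billiard trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two closing lemmas in the $C^\infty$ topology, which prescribe direction as well as position. On a closed Riemannian three-manifold, a small conformal change supported in a small ball produces a closed embedded minimal surface with a tangent plane in any given open set of planes. On a compact surface with boundary, convex or not, a small conformal change produces a periodic billiard trajectory through any given open subset of the phase space. For generic metrics, such tangent planes and such trajectories are therefore dense. The proofs compare the Weyl law for min-max widths with the second order effect of a rapidly oscillating conformal factor.
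\end{abstract}

\maketitle

\section{Introduction and results}

Irie \cite{Ir1} proved that certain min-max values on the loop space of a Riemannian manifold with boundary are lengths of billiard trajectories. This produces a closed trajectory and bounds its length, but does not say where the trajectory goes. Here we use min-max values to prescribe a point and a direction, at the cost of a $C^\infty$-small change of the metric. The same mechanism works for billiard trajectories on surfaces and for minimal surfaces in three-manifolds.

\subsection{Definitions}
Ambient manifolds are smooth and connected. Spaces of functions and of metrics carry the $C^\infty$ topology. A property is \emph{generic} if it holds on a countable intersection of open dense sets.

For a three-manifold $M$, let $G(M)$ be the bundle of unoriented tangent two-planes. For a compact surface $Q$ with boundary, let $S(Q)$ be the bundle of oriented directions over $\interior Q$. Neither bundle depends on a metric.

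As in \cite{Ir1}, a \emph{periodic billiard trajectory} is a closed curve in $Q$ which is a unit speed geodesic apart from finitely many bounce times. At a bounce time it lies on $\partial Q$, its tangential velocity is continuous, and its normal velocity is nonzero and changes sign. We call the trajectory \emph{transversal} if it meets $\partial Q$ only at bounce times.

\subsection{Tangent planes of minimal surfaces}

\begin{thm}\label{thm:min}
Let $(M,g)$ be a closed Riemannian three-manifold, $U\subset G(M)$ a nonempty open set, and $\mathscr N$ a neighborhood of $0$ in $C^\infty(M)$. There exists $w\in\mathscr N$, supported in the projection of $U$, such that $e^{2w}g$ has a closed embedded minimal surface with a tangent plane in $U$.
\end{thm}

\begin{cor}\label{cor:min}
For a generic metric on $M$, the tangent planes of closed embedded minimal surfaces are dense in $G(M)$. The same holds for a generic metric in any given conformal class.
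\end{cor}

Irie--Marques--Neves \cite{IMN} proved that, generically, the union of closed minimal hypersurfaces is dense in $M$. Marques--Neves--Song \cite{MNS} proved that a sequence of them equidistributes in $M$, and also computed the limiting averages of traces of symmetric two-tensors. These results hold in dimensions $3$ to $7$. They determine only finitely many moments of the distribution of tangent planes at a point. For example, the coordinate tori in the standard flat three-torus have the correct moments and use only three planes. Corollary \ref{cor:min} shows that in dimension three a generic metric omits no open set of planes.

\subsection{Periodic billiard trajectories}

\begin{thm}\label{thm:bil}
Let $(Q,g)$ be a compact Riemannian surface with nonempty boundary, $U\subset S(Q)$ a nonempty open set, and $\mathscr N$ a neighborhood of $0$ in $C^\infty(Q)$. There exists $w\in\mathscr N$ such that $e^{2w}g$ has a transversal periodic billiard trajectory passing through $U$.
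\end{thm}

\begin{cor}\label{cor:bil}
For a generic metric on $Q$, transversal periodic billiard trajectories are dense in $S(Q)$. The same holds for a generic metric in any given conformal class.
\end{cor}

No convexity of $\partial Q$ is assumed. The billiard flow is then singular, and variational methods may yield curves that glide along the boundary. Benci--Giannoni \cite{BG} and Irie \cite{Ir1} exclude gliding by a Morse index bound. We remove it by a further perturbation.

The closing problem for geodesic flows is raised by Pugh--Robinson \cite[Section 10]{PR}. Its difficulty is that a change of metric cannot be localized in phase space. Rifford \cite{Ri} closed geodesics by $C^1$-small changes of the metric. Irie \cite{Ir2} derived the $C^\infty$ closing lemma for three-dimensional Reeb flows from a Weyl law, and showed that closed geodesics are generically dense in a closed surface. Equidistribution in the surface is due to Li--Staffa \cite{LS} and Liu--Liu \cite{LL}.

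\begin{rem}
Let $U$ shrink to one plane or one direction, and pull back by a diffeomorphism close to the identity. We see that the closed object can be made exactly tangent to that plane or direction by a $C^\infty$-small change of the metric.
\end{rem}

\begin{rem}
Two natural extensions are not proved here. Theorem \ref{thm:bil} perturbs the metric, so it does not give a closing lemma for Euclidean tables in which only the boundary moves. Theorem \ref{thm:min} is limited to dimension three, because Lemma \ref{lem:curv} fails in higher dimensions, as the product of a catenoid and a line shows.
\end{rem}

\subsection{Idea of the proof}
Choose coordinates in which the level sets of a coordinate $y$ are tangent to $U$. Multiply the metric by $e^{2u}$, where $u=\lambda^{-N}a\cos\lambda y$ and $a$ is a bump function. A minimal hypersurface crossing these layers transversally puts less of its area in the layers where $u>0$ than the ambient volume does. This is the familiar second order effect in the homogenization of a layered medium. Section 2 proves a uniform version of it.

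On the other hand, the Weyl law forces some minimal hypersurface of a nearby metric to average a given function almost as high as the volume does. This idea comes from \cite{Ir2,IMN,MNS}, and Section 3 gives the form we need. Such a hypersurface cannot be uniformly transversal to the layers. Section 4 completes the proof of Theorem \ref{thm:min}. Section 5 deals with the boundary, and Section 6 completes the proof of Theorem \ref{thm:bil}.

\section{An oscillating perturbation}

In Sections 2--4 we let $n\in\{2,3\}$ and $m:=n-1$. When $n=2$, a minimal hypersurface means a union of geodesics. We write $|\Sigma|$ for the $m$-dimensional volume of $\Sigma$. Integrals over $\Sigma$ use the metric for which $\Sigma$ is minimal.

\subsection{Setting}
Let $B_R$ be the Euclidean ball of radius $R$ in $\R^m\times\R$, with coordinates $(X,y)$. A hyperplane is \emph{$\theta$-steep} if its Euclidean angle with $\{y=0\}$ is at least $\theta$. We fix $\theta>0$, a metric $g$ on $\overline{B_3}$, a nonzero function $a\in C_c^\infty(B_1)$, and an integer $N\ge5$. We also fix a neighborhood $\mathscr G$ of $g$ which is bounded in $C^{N+10}$ and consists of metrics $\ge g/2$. For $\lambda\ge1$, put
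\[
\ep:=\lambda^{-N},\qquad u:=\ep a\cos\lambda y,\qquad h:=a\cos\lambda y-\frac m2\,\ep a^2 .
\]
All constants in this section depend only on the fixed data.

\begin{prop}\label{prop:osc}
There are $c_0,C_0>0$ such that the following hold for all large $\lambda$.
\begin{enumerate}
\item[(i):] $\int h\,d\vol_{e^{2u}g}\ge c_0\ep$.
\item[(ii):] Let $\tilde g\in\mathscr G$, and let $\Sigma$ be a minimal hypersurface of $e^{2u}\tilde g$, properly immersed in $B_3$, with $|\Sigma|<\infty$. If all its tangent hyperplanes are $\theta$-steep, then
\[
\int_\Sigma h\le C_0\frac{\ep}{\lambda}\,|\Sigma| .
\]
\end{enumerate}
\end{prop}

In the next two subsections, $\tilde g$ and $\Sigma$ are as in (ii).

\subsection{Decomposition into sheets}

\begin{lem}\label{lem:curv}
The Euclidean second fundamental form of $\Sigma$ is uniformly bounded on $B_2$.
\end{lem}
\begin{proof}
The metrics $e^{2u}\tilde g$ are bounded in $C^5$. For $n=2$, the geodesic equation gives the claim.

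Let $n=3$, and suppose that the claim fails along a sequence $\Sigma_i$ with second fundamental forms $A_i$. Take $P_i$ maximizing $(5/2-|P|)|A_i(P)|$ on $\Sigma_i\cap\overline{B_{5/2}}$, and dilate about $P_i$ by the factor $|A_i(P_i)|$. The dilated surfaces have bounded curvature on larger and larger balls. By Schauder estimates, a subsequence converges in the pointed $C^2$ sense to a complete, connected, immersed, nonflat minimal surface for a constant metric on $\R^3$. Its tangent planes are $\theta$-steep, so the Gauss map of its universal cover omits an open set. This contradicts Osserman's theorem \cite{Os}: a complete simply connected minimal surface in $\R^3$ whose Gauss map omits an open set is a plane.
\end{proof}

Let $P\in\Sigma\cap B_1$. By steepness, Lemma \ref{lem:curv} and Schauder estimates, there is a uniform $\rho>0$ with the following property. After an orthogonal change of the variable $X=(x,z)$, a neighborhood of $P$ in $\Sigma$ is a graph $z=v(x,y)$ in $B_{3/2}$. Its domain is the disc $D\subset\R^m$ of radius $\rho$ centered at the projection of $P$, and $\|v\|_{C^{2,1/2}(D)}$ is uniformly bounded. The variable $x$ is absent when $n=2$. The phase $y$ is one of the independent variables of the graph.

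For a function $\Phi(x,y,z,q,p)$, write $\Phi[v]:=\Phi(x,y,v,v_x,v_y)$. Let $F$ be the area integrand of $\tilde g$, so that the graph has $\tilde g$-area $\mathscr F(v):=\int_DF[v]$. The function $F$ is uniformly convex in $(q,p)$ on bounded sets. By decreasing $\rho$, we arrange two further properties.
\begin{enumerate}
\item[(a):] The second variation of $\mathscr F$ is uniformly coercive on $W^{1,2}_0(D)$, at all functions within $C^1$-distance $1$ of $v$.
\item[(b):] The graph has connected intersection with each Euclidean ball of radius $\rho/4$ containing $P$.
\end{enumerate}
Property (a) follows from the Poincar\'e inequality. For (b), the squared distance from the graph point over $(x,y)$ to the center of the ball is convex on $D$ when $\rho$ is small.

Choose finitely many balls $V_\alpha$ of radius $\rho/4$, and smooth functions $\chi_\alpha\ge0$ supported in the concentric balls of radius $\rho/8$, with $\sum\chi_\alpha=1$ on $\supp a$. A \emph{sheet} is a component $S$ of the preimage of $V_\alpha$ in $\Sigma$ which meets $\supp(a\chi_\alpha)$. By (b), each sheet is the intersection of $V_\alpha$ with one graph as above, where $P\in S\cap\supp(a\chi_\alpha)$. The area of a sheet is bounded below. Hence the number of sheets is $O(|\Sigma|)$.

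\subsection{The estimate on one sheet}

\begin{lem}\label{lem:sheet}
Let $S\subset V_\alpha$ be a sheet, and put $\varphi:=a\chi_\alpha$. Then
\[
\int_S\varphi\cos\lambda y\le\frac{m\ep}{2}\int_Sa\varphi+O(\ep/\lambda).
\]
\end{lem}
\begin{proof}
The area of the graph in the metric $e^{2u}\tilde g$ is $\int_D(e^{mu}F)[v]$. Minimality means that
\begin{equation}\label{eq:EL}
\int_D e^{mu[v]}\Big(F_q[v]\,\eta_x+F_p[v]\,\eta_y+(F_z+mu_zF)[v]\,\eta\Big)=0
\end{equation}
for all $\eta\in W^{1,2}_0(D)$.

\emph{Step 1: comparison with an unperturbed solution.}
The Euler--Lagrange expression of $\mathscr F$ at $v$ has $C^{1/2}$-norm $O(\|u\|_{C^2})=O(\ep\lambda^2)$, which tends to $0$. By (a) and Schauder estimates, the linearized Dirichlet problem at $v$ has a uniformly bounded inverse. The inverse function theorem gives a critical point $v_0$ of $\mathscr F$, equal to $v$ on $\partial D$ and close to $v$ in $C^{2,1/2}$. By interior regularity, $v_0$ is uniformly bounded in $C^{N+5}$ on the concentric disc $D'$ of radius $\rho/2$.

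Put $\zeta:=v-v_0$. We have $|u|+|u_z|=O(\ep)$, since $u$ oscillates only in $y$. Thus \eqref{eq:EL} gives $|d\mathscr F(v)\zeta|\le C\ep\|\zeta\|_{W^{1,2}}$. Since $d\mathscr F(v_0)\zeta=0$, property (a) implies
\begin{equation}\label{eq:zeta}
\|\zeta\|_{W^{1,2}(D)}=O(\ep).
\end{equation}

\emph{Step 2: an expansion.}
Suppose that $\Phi$ is bounded in $C^{N+2}$ and vanishes for $(x,y)\notin D'$. We claim that
\begin{equation}\label{eq:exp}
\int e^{i\lambda y}(e^{mu}\Phi)[v]=\int e^{i\lambda y}\Big((mu\Phi)[v_0]+\Phi_p[v_0]\,\zeta_y\Big)+O(\ep/\lambda).
\end{equation}
Indeed, Taylor's formula gives
\[
(e^{mu}\Phi)[v]=\Phi+mu\Phi+\Phi_z\zeta+\Phi_q\zeta_x+\Phi_p\zeta_y+O(\ep^2+\zeta^2+|\nabla\zeta|^2),
\]
with the coefficients evaluated at $v_0$. By \eqref{eq:zeta}, the remainder contributes $O(\ep^2)$. The first term contributes $O(\lambda^{-N-1})=O(\ep/\lambda)$, by $N+1$ integrations by parts in $y$. After an integration by parts in $x$, the third and fourth terms contribute $\int e^{i\lambda y}\sigma\zeta$, where $\sigma$ has compact support and bounded $C^1$-norm. One integration by parts in $y$ and \eqref{eq:zeta} bound this by $O(\ep/\lambda)$. This proves \eqref{eq:exp}. In particular, both sides of \eqref{eq:exp} are $O(\ep)$.

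\emph{Step 3: elimination of $\zeta_y$.}
Put $\beta:=(\varphi F_p/F_{pp})[v_0]$. This is a function of $(x,y)$ supported in $D'$. Take $\eta=e^{i\lambda y}\beta$ in \eqref{eq:EL}. The terms in which the derivative does not fall on $e^{i\lambda y}$ are $O(\ep)$, by Step 2 and $u_z=O(\ep)$. Therefore
\[
\int e^{i\lambda y}(e^{mu}\beta F_p)[v]=O(\ep/\lambda).
\]
Applying \eqref{eq:exp} with $\Phi=\beta F_p$, we get
\[
\int e^{i\lambda y}(\varphi F_p)[v_0]\,\zeta_y=-\int e^{i\lambda y}\Big(mu\varphi\frac{F_p^2}{F_{pp}}\Big)[v_0]+O(\ep/\lambda).
\]
Now apply \eqref{eq:exp} with $\Phi=\varphi F$, and use $2e^{i\lambda y}\cos\lambda y=1+e^{2i\lambda y}$. The result is
\[
\int_S\varphi e^{i\lambda y}=\frac{m\ep}{2}\int\Big(a\varphi\Big(F-\frac{F_p^2}{F_{pp}}\Big)\Big)[v_0]+O(\ep/\lambda).
\]
Here $a\varphi\ge0$, $F_{pp}>0$, and $\int(a\varphi F)[v_0]=\int_Sa\varphi+O(\ep)$. Taking real parts proves the lemma.
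\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:osc}}]
Summing Lemma \ref{lem:sheet} over all sheets gives (ii). For (i), we expand $e^{nu}=1+n\ep a\cos\lambda y+O(\ep^2)$ and integrate the oscillating terms by parts. This gives
\[
\int h\,d\vol_{e^{2u}g}=\frac{n-m}{2}\,\ep\int a^2\,d\vol_g+O(\ep/\lambda),
\]
and $n-m=1$.
\end{proof}

\section{Variation of widths}

A compact Riemannian $n$-manifold $(\Omega,g)$, possibly with boundary, has a sequence of positive min-max values $\omega_k(\Omega,g)$, $k\ge1$, called its \emph{widths}. We need only the following known properties.
\begin{enumerate}
\item[W-(i):] If $g\le c^2g'$, then $\omega_k(\Omega,g)\le c^m\omega_k(\Omega,g')$. If $\Omega'\subset\Omega$ is a compact smooth subdomain, then $\omega_k(\Omega',g)\le\omega_k(\Omega,g)$. See \cite[Sections 2 and 3]{LMN}.
\item[W-(ii):] There is a constant $a_n>0$ such that $k^{-1/n}\omega_k(\Omega,g)\to a_n\vol(\Omega,g)^{m/n}$ as $k\to\infty$. This is the Weyl law of \cite{LMN}.
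\item[W-(iii):] If $\Omega$ is closed, $\omega_k(\Omega,g)$ is a finite sum, with repetitions allowed, of lengths of closed geodesics when $n=2$ \cite{CM}, and of areas of closed embedded minimal surfaces when $n=3$ \cite[Proposition 2.2]{IMN}.
\end{enumerate}

We shall differentiate $\omega_k$ along a given path of metrics. In \cite{MNS} this is done after a perturbation of the path. The following variant of Sard's theorem makes that perturbation unnecessary.

\begin{lem}\label{lem:sard}
Let $t,A,p$ be smooth functions on a finite dimensional manifold $Z$, and let $c$ be a Lipschitz function on an interval. For almost every $s$, each $x\in Z$ with
\[
t(x)=s,\qquad A(x)=c(s),\qquad (dA-p\,dt)_x=0
\]
satisfies $p(x)=c'(s)$.
\end{lem}
\begin{proof}
Put $\omega:=dA-p\,dt$. Call $x$ \emph{bad} if it satisfies the three equations for some $s$ at which $c'(s)$ exists and differs from $p(x)$. We prove by induction on $d:=\dim Z$ that $t$ maps the bad points to a null set. The case $d=0$ is clear. For $d>0$, we work in a chart.

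A point where $\omega$ vanishes to finite order is a regular zero of some partial derivative of a coefficient of $\omega$. Such points lie on countably many hypersurfaces. A bad point stays bad after restriction to a hypersurface, so the induction hypothesis deals with them. Sard's theorem deals with the critical points of $t$.

We are left with coordinates $x=(t,z)$ and bad points at which $\omega$ vanishes to infinite order. These points form a countable union of sets $E$ of the following kind. The set $E$ lies in a compact cube, and for some $\eta>0$ every $x=(t,z)\in E$ satisfies $|p(x)-c'(t)|\ge2\eta$ and
\[
|c(t')-c(t)-c'(t)(t'-t)|\le\eta|t'-t|\qquad\text{for }|t'-t|\le\eta .
\]
Let $x,x'\in E$ be at distance at most $\rho$. At $x$ we have $\partial_tA=p$, and $d_zA$ vanishes to infinite order. Hence
\[
c(t')-c(t)=A(x')-A(x)=p(x)(t'-t)+O(\rho|t'-t|)+O(\rho^{d+1}).
\]
For small $\rho$, this forces $|t'-t|=O(\rho^{d+1})$. Since $O(\rho^{-d})$ sets of diameter $\rho$ cover $E$, the set $t(E)$ has outer measure $O(\rho)$. We let $\rho\to0$.
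\end{proof}

\begin{prop}\label{prop:width}
Let $(M,g_0)$ be a closed Riemannian $n$-manifold, $h\in C^\infty(M)$, and $g_t:=e^{2th}g_0$. Suppose that $\omega_k(M,g_\tau)>e^{mb\tau}\omega_k(M,g_0)$ for some $k$, $b$ and $\tau>0$. Then for some $t\in(0,\tau)$, the metric $g_t$ has a closed geodesic $(n=2)$ or a closed embedded minimal surface $(n=3)$ $\Sigma$ with
\[
|\Sigma|\le\omega_k(M,g_t),\qquad\int_\Sigma h>b\,|\Sigma| .
\]
\end{prop}
\begin{proof}
Near each pair $(t,\Sigma)$ consisting of a parameter and such a hypersurface, the problem has a finite dimensional reduction. By this we mean a smooth function $A(t,z)$ whose critical points in $z$ correspond to minimal hypersurfaces of $g_t$, including all nearby ones, and whose critical values are their volumes. For $n=2$, take the length of geodesic polygons with short nonzero sides. For $n=3$, take the Lyapunov--Schmidt reduction of the area functional on normal graphs over $\Sigma$. At a critical point, the first variation formula gives $\partial_tA=m\int_\Sigma h$.

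By separability, countably many reductions cover all pairs. Their finite sums, with independent variables $z$, also form a countable family. The function $c(t):=\omega_k(M,g_t)$ is Lipschitz by W-(i). We apply Lemma \ref{lem:sard} to each sum, with $p=\partial_tA$, and use W-(iii). For almost every $t$, we obtain hypersurfaces $\Sigma_j$ with
\[
c(t)=\sum_j|\Sigma_j|,\qquad c'(t)=m\sum_j\int_{\Sigma_j}h .
\]
By assumption, $c'>mbc$ on a set of positive measure. For almost every $t$ in this set, one of the $\Sigma_j$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:min}}

The first part of the argument is common to both theorems.

\begin{lem}\label{lem:family}
Let $(M,g)$ be a compact Riemannian $n$-manifold, possibly with boundary. Let $U$ be a nonempty open set of tangent hyperplanes over $\interior M$, and $\mathscr N$ a neighborhood of $0$ in $C^\infty(M)$. There are numbers $b,\tau>0$ and functions $u,h$, supported in a compact ball $B$ in the projection of $U$, with the following properties. Here $g_t:=e^{2(u+th)}g$ and $0\le t\le\tau$.
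\begin{enumerate}
\item[(i):] $u+th\in\mathscr N$.
\item[(ii):] $\vol(M,g_\tau)\ge e^{2nb\tau}\vol(M,g_0)$.
\item[(iii):] Let $\Sigma$ be a minimal hypersurface of $g_t$, properly immersed in $\interior B$, with $0<|\Sigma|<\infty$ and $\int_\Sigma h\ge b|\Sigma|$. Then $\Sigma$ has a tangent hyperplane in $U$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a chart $B=\overline{B_3}$ and $\theta>0$ such that every hyperplane over $B$ which is not $\theta$-steep belongs to $U$. Choose $l$ such that $\mathscr N$ contains a $C^l$-ball about $0$. Put $N:=l+5$, and define $u,h$ as in Section 2.1. Then $\|u\|_{C^l}\to0$ as $\lambda\to\infty$.

Let $2b$ be the mean value of $h$ on $(M,e^{2u}g)$. By Proposition \ref{prop:osc} (i), $b/\ep$ is bounded below by a positive constant. We fix $\lambda$ so large that $u$ lies in the open $C^l$-ball, Proposition \ref{prop:osc} applies, and $b>C_0\ep/\lambda$. Next we take $\tau$ so small that (i) holds and $e^{2th}g\in\mathscr G$ for $0\le t\le\tau$. Now (ii) is Jensen's inequality, and (iii) follows from Proposition \ref{prop:osc} (ii).
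\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:min}}]
Take $g_t$ from Lemma \ref{lem:family}. By (ii) and W-(ii), the ratio $\omega_k(M,g_\tau)/\omega_k(M,g_0)$ has a limit which is at least $e^{2mb\tau}$. So Proposition \ref{prop:width} applies for large $k$. It gives a closed embedded minimal surface $\Sigma$ of some $g_t$ with $\int_\Sigma h>b|\Sigma|$. By (iii), applied to $\Sigma\cap\interior B$, this surface has a tangent plane in $U$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:min}}]
Consider the metrics having a nondegenerate closed embedded minimal surface with a tangent plane in $U$. They form an open set, by the implicit function theorem (see \cite{Wh}).

For density, take $\Sigma$ from Theorem \ref{thm:min}. As in \cite{IMN}, multiply the metric by $e^{2s\phi}$, where $\phi$ equals the squared distance to $\Sigma$ near $\Sigma$. The surface stays minimal, and its Jacobi operator shifts by a nonzero multiple of $s$. Hence it is nondegenerate for small $s\ne0$.

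All our perturbations are conformal, so the set is also dense in each conformal class. We let $U$ run through a countable base of $G(M)$.
\end{proof}

\section{Weak billiard trajectories}

Let $(Q,g)$ be a compact Riemannian surface with nonempty boundary. In a collar we write $g=dr^2+f(r,s)^2ds^2$, where $r$ is the distance to $\partial Q$ and $f(0,s)=1$. Put $\kappa:=-f_r/f$. On $\partial Q$, this is the geodesic curvature.

\subsection{Definition and structure}
A \emph{weak trajectory} is a Lipschitz curve $\gamma$ in $Q$, with unit speed almost everywhere, such that
\[
\nabla_t\dot\gamma=\mu\,\partial_r
\]
in the sense of distributions. Here $\mu\ge0$ is a locally finite measure supported on $\gamma^{-1}(\partial Q)$. The velocity of $\gamma$ has locally bounded variation. In the collar, the equation reads
\begin{equation}\label{eq:collar}
\frac{d}{dt}(f^2\dot s)=ff_s\dot s^2,\qquad\ddot r=-K+\mu,\qquad K:=\kappa f^2\dot s^2 .
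\end{equation}
We call $f^2\dot s$ the \emph{tangential momentum}. The reverse of a weak trajectory is again one.

\begin{lem}\label{lem:compact}
Let $g_i\to g$ be metrics equal to $g$ on a fixed collar, and let $T_i\to T>0$ and $\delta_i\to0$. Suppose that curves $\gamma_i:[0,T_i]\to Q$ satisfy, with respect to $g_i$,
\[
|\dot\gamma_i|\le1,\qquad\int(1-|\dot\gamma_i|)\,dt\to0,\qquad\nabla_t\dot\gamma_i=\mu_i\partial_r,
\]
where $\mu_i\ge0$ is supported at times when $r\le\delta_i$. Then a subsequence converges uniformly to a weak trajectory $\gamma$ of $g$. The convergence is smooth near times when $\gamma\in\interior Q$, and the tangential momenta converge locally uniformly in the collar.
\end{lem}
\begin{proof}
Extend $\partial_r$ to a smooth vector field on $Q$. Pairing the equation with this field and integrating, we obtain
\begin{equation}\label{eq:mass}
\int d\mu_i\le C(1+T_i).
\end{equation}
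Thus the velocities have uniformly bounded variation. Along a subsequence they converge in $L^1$, and the measures converge weakly. So the limit has unit speed and satisfies the equation. The last two claims follow from the geodesic equation and from the first equation in \eqref{eq:collar}.
\end{proof}

The next lemma is an elementary case of the uniqueness of generalized rays at tangencies of finite order, due to Melrose--Sj\"ostrand \cite{MS}. We prove it directly for our definition.

\begin{lem}\label{lem:unique}
Suppose that $\kappa|_{\partial Q}$ has only simple zeros. On a compact interval, a weak trajectory consists of finitely many arcs of $\partial Q$ and finitely many geodesic segments with interiors in $\interior Q$. Its velocity is continuous except at transversal reflections. It is determined by its position and velocity at one time when it lies in $\interior Q$.
\end{lem}
\begin{proof}
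It suffices to describe $\gamma$ for small $t>0$ when $\gamma(0)\in\partial Q$, and then to reverse time. By \eqref{eq:collar}, the functions $\dot s$, $K$ and $e:=1-f^2\dot s^2$ are Lipschitz. Almost everywhere, $e=\dot r^2$ and $\dot e=-2K\dot r$.

If $e(0)>0$, then the one-sided limits of $\dot r$ have modulus $\sqrt{e(0)}$. Since $r\ge0$, this is a transversal reflection.

Suppose that $e(0)=0$. Then the velocity is continuous at $0$, and $\sqrt{e(t)}\le\int_0^t|K|$. The function $I:=e+2Kr$ satisfies $I(0)=0$ and $\dot I=2\dot Kr$. There are three cases.

If $K(0)<0$, then $r$ is strictly convex, so $r>0$ for small $t>0$. Thus $\gamma$ continues as a geodesic.

If $K(0)>0$, then $|\dot I|\le CI$ for small $t$. Hence $I\equiv0$ and $r\equiv0$, and $\gamma$ glides along $\partial Q$.

If $K(0)=0$, put $c:=\kappa_s(\gamma(0))\dot s(0)$, which is nonzero. From $r=O(t^2)$ we get $K=ct+O(t^2)$. It follows that $e=O(t^4)$, $r=O(t^3)$ and $\dot K=c+O(t)$. When $c<0$, the curve continues as a geodesic, as in the first case. When $c>0$, we have $\dot I\le(\dot K/K)I$ for small $t>0$. Thus $I/K$ is nonnegative, nonincreasing, and $O(t^3)$. So $I\equiv0$, and $\gamma$ glides.

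In every case, the position and the incoming velocity determine the continuation. The finiteness statement follows from compactness of the interval.
\end{proof}

\subsection{Approximation by closed surfaces}
We replace the boundary by a steep repulsive potential, as in \cite{BG} and \cite[Sections 2 and 3]{Ir1}. We then pass to the Jacobi metric and cap off the boundary, so that Proposition \ref{prop:width} applies.

\begin{prop}\label{prop:weak}
Let $g_0$ be a metric on $Q$, $h\in C_c^\infty(\interior Q)$, and $g_t:=e^{2th}g_0$. Suppose that $b,\tau>0$ satisfy $\vol(Q,g_\tau)>e^{2b\tau}\vol(Q,g_0)$. Then for some $t\in[0,\tau]$, the metric $g_t$ has a periodic weak trajectory $\gamma$ with $\int_\gamma h\ge b|\gamma|$.
\end{prop}
\begin{proof}
Attach discs to $Q$ to get a closed surface $M$. Extend $g_0$ so that the discs have small area, and extend $h$ by zero. Let $Q'\subset\interior Q$ be the complement of a thin collar. If the discs and the collar are small enough, W-(ii) gives $k$ such that
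\begin{equation}\label{eq:gap}
\omega_k(Q',g_\tau)>e^{b\tau}\omega_k(M,g_0).
\end{equation}

For small $\delta>0$, take a smooth nondecreasing function $\psi=\psi_\delta$ of $r$ with these properties: $\psi=\delta$ for $r\le0$, $\psi=1$ for $r\ge2\delta$, and $\psi'\ge1/(2\delta)$ wherever $2\delta\le\psi\le1-\delta$. We regard $\psi$ as a function on $M$, equal to $\delta$ outside $Q$. The metric $\psi g_t$ is at most $g_t$, and equals $g_t$ on $Q'$. By W-(i) and \eqref{eq:gap},
\[
\omega_k(M,\psi g_\tau)>e^{b\tau}\omega_k(M,\psi g_0).
\]
Proposition \ref{prop:width} gives $t_\delta$ and a closed geodesic of $\psi g_{t_\delta}$ on which the average of $h$ exceeds $b$. Its length is at most $L:=\max_{0\le t\le\tau}\omega_k(M,g_t)$, which does not depend on $\delta$.

Consider the components of the part of this geodesic where $\psi>2\delta$. Since $b>0$, one of them, $\gamma_\delta$, also has average of $h$ greater than $b$. Either $\gamma_\delta$ is the whole closed geodesic, or it is an arc whose ends lie on $\{\psi=2\delta\}$.

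Parametrize $\gamma_\delta$ on $[0,T_\delta]$ so that $|\dot\gamma_\delta|^2=\psi$ with respect to $g_{t_\delta}$. By the Maupertuis principle,
\[
\nabla_t\dot\gamma_\delta=\tfrac12\psi'\,\partial_r,\qquad\int\psi\,dt\le L .
\]
The argument for \eqref{eq:mass} gives $\int\psi'\,dt\le C(1+T_\delta)$. Hence the time spent in $\{\psi\le1-\delta\}$ is at most $2C\delta(1+T_\delta)$, and
\[
T_\delta\le\frac{L}{1-\delta}+2C\delta(1+T_\delta).
\]
So $T_\delta$ is bounded, and the speed tends to $1$ in $L^1$. The times $T_\delta$ are bounded below, because $\gamma_\delta$ meets $\supp h$ and either reaches the collar or is a closed geodesic outside it.

Let $\delta\to0$ along a subsequence with $t_\delta\to t$, and apply Lemma \ref{lem:compact}. If the curves $\gamma_\delta$ are closed, their periodic extensions converge to a periodic weak trajectory. Otherwise their speed at the ends is $\sqrt{2\delta}$. The limit then has both ends on $\partial Q$, with zero tangential momentum there. Following it forward and then backward gives a periodic weak trajectory. In both cases the average of $h$ is at least $b$.
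\end{proof}

\subsection{Removing tangencies}
A time $t$ is \emph{simple} for a periodic weak trajectory $\gamma$ if $\gamma(t)\in\interior Q$ and the image of $\gamma$ near $\gamma(t)$ is a single geodesic arc. Under the assumption of Lemma \ref{lem:unique}, all but finitely many interior times in a period are simple.

\begin{lem}\label{lem:regular}
Suppose that $\kappa|_{\partial Q}$ has only simple zeros, and that $g$ has a periodic weak trajectory through an open set $U\subset S(Q)$. Then there are arbitrarily $C^\infty$-small functions $w$ such that $e^{2w}g$ has a transversal periodic billiard trajectory through $U$.
\end{lem}
\begin{proof}
Periodic trajectories can be reversed, so we may assume that $U=-U$. Let $\gamma$ be the given trajectory and $T$ its minimal period.

Suppose first that $\gamma$ never passes through an interior point in two opposite directions. We put the origin of time at a simple time, and set $T_0:=T$. In the remaining case, Lemma \ref{lem:unique} shows that $\gamma(-t)=\gamma(t)$ after a shift of time. Then $\gamma$ reflects perpendicularly at the times $0$ and $T/2$, and we set $T_0:=T/2$. In both cases, uniqueness and the minimality of $T$ show that $\gamma|_{(0,T_0)}$ visits the point $\gamma(t)$ only once for each simple $t\in(0,T_0)$.

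Choose simple times $0<t_1<t_2<T_0$ such that $\gamma$ lies in $\interior Q$ on $(0,t_1]\cup[t_2,T_0)$, and passes through $U$ at a time in $(t_1,t_2)$. Choose disjoint small discs $D_1,D_2$ about $\gamma(t_1),\gamma(t_2)$, each meeting $\gamma$ in one arc.

Almost every initial vector has a billiard trajectory defined for all times and meeting $\partial Q$ only transversally \cite[Chapter 6]{CFS}. Take such trajectories $\gamma_j$ with $\dot\gamma_j(t_1)\to\dot\gamma(t_1)$. By Lemmas \ref{lem:compact} and \ref{lem:unique}, $\gamma_j\to\gamma$ uniformly on $[0,T_0]$, and smoothly near interior times.

Using fixed cutoff functions, form a curve $\Gamma_j$ which switches from $\gamma$ to $\gamma_j$ inside $D_1$, and back to $\gamma$ inside $D_2$. Its geodesic curvature is supported in the two switching arcs and tends to $0$ in $C^\infty$. In normal coordinates along these arcs, let $w_j$ be the product of the normal coordinate, the geodesic curvature, and a fixed cutoff function. Then $w_j\to0$ in $C^\infty$, and the arcs are geodesics of $e^{2w_j}g$.

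For large $j$, the rest of $\Gamma_j$ avoids $\supp w_j$, and $\Gamma_j$ passes through $U$. In the first case, $\Gamma_j$ is a transversal periodic billiard trajectory of $e^{2w_j}g$. In the second case, we get one by following $\Gamma_j$ forward and then backward.
\end{proof}

\section{Proof of Theorem \ref{thm:bil}}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:bil}}]
We make three arbitrarily small conformal changes.

First, multiply $g$ by $e^{2\phi}$, where $\phi=\sigma r$ near $\partial Q$ for a small constant $\sigma$. This replaces $\kappa|_{\partial Q}$ by $\kappa|_{\partial Q}-\sigma$. By Sard's theorem, we can choose $\sigma$ so that the new curvature has only simple zeros.

Second, apply Lemma \ref{lem:family} with $n=2$ to the set of lines spanned by the directions in $U$. The resulting metrics $g_t$ agree with the previous one near $\partial Q$. By (ii) of that lemma and Proposition \ref{prop:weak}, some $g_t$ has a periodic weak trajectory $\gamma$ with $\int_\gamma h\ge b|\gamma|$. The part of $\gamma$ in $\interior B$ is a nonempty union of properly immersed geodesics. By (iii), either $\gamma$ or its reverse passes through $U$.

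Third, apply Lemma \ref{lem:regular}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:bil}}]
Call a transversal periodic trajectory \emph{nondegenerate} if $1$ is not an eigenvalue of its linearized return map. By the implicit function theorem, the metrics having a nondegenerate trajectory through $U$ form an open set. As for Corollary \ref{cor:min}, it suffices to make the trajectory $\gamma$ of Theorem \ref{thm:bil} nondegenerate by a small conformal change.

Near a simple time, take Fermi coordinates $(\sigma,\nu)$, with $\sigma$ along $\gamma$. Let $\beta(\sigma)\ge0$ be a bump function, and let $w_s$ be $-s\beta(\sigma)\nu^2/2$ times a cutoff function in $\nu$. The curve $\gamma$ remains a trajectory of the metric multiplied by $e^{2w_s}$. The Gauss curvature along it changes from $R$ to $R+s\beta$.

The linearized return map $P_s$ is the monodromy of $J''+(R+s\beta)J=0$, with real jump matrices of determinant one at the bounces. These matrices do not depend on $s$, so $\det(P_s-1)$ is an entire function of $s$.

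For $s=i$, the quantity $\operatorname{Im}(\bar JJ')$ is unchanged at the bounces and has derivative $-\beta|J|^2$. A solution fixed by $P_i$ must therefore vanish on an interval, and hence everywhere. Thus $\det(P_i-1)\ne0$. It follows that $\gamma$ is nondegenerate for all small real $s\ne0$.
\end{proof}

\begin{thebibliography}{MNS}

\bibitem[BG]{BG} V. Benci, F. Giannoni, \emph{Periodic bounce trajectories with a low number of bounce points}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 73--93.

\bibitem[CM]{CM} O. Chodosh, C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023), 245--342.

\bibitem[CFS]{CFS} I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, \emph{Ergodic theory}, Springer, 1982.

\bibitem[Ir1]{Ir1} K. Irie, \emph{Periodic billiard trajectories and Morse theory on loop spaces}, Comment. Math. Helv. 90 (2015), 225--254.

\bibitem[Ir2]{Ir2} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015), 357--363.

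\bibitem[IMN]{IMN} K. Irie, F. C. Marques, A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018), 963--972.

\bibitem[LS]{LS} X. Li, B. Staffa, \emph{On the equidistribution of closed geodesics and geodesic nets}, arXiv:2205.13694.

\bibitem[LMN]{LMN} Y. Liokumovich, F. C. Marques, A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018), 933--961.

\bibitem[LL]{LL} H. Liu, L. Liu, \emph{Equidistributed closed geodesics on closed Finsler and Riemannian surfaces}, arXiv:2206.15152.

\bibitem[MNS]{MNS} F. C. Marques, A. Neves, A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019), 421--443.

\bibitem[MS]{MS} R. B. Melrose, J. Sj\"ostrand, \emph{Singularities of boundary value problems. I}, Comm. Pure Appl. Math. 31 (1978), 593--617.

\bibitem[Os]{Os} R. Osserman, \emph{Proof of a conjecture of Nirenberg}, Comm. Pure Appl. Math. 12 (1959), 229--232.

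\bibitem[PR]{PR} C. Pugh, C. Robinson, \emph{The $C^1$ closing lemma, including Hamiltonians}, Ergodic Theory Dynam. Systems 3 (1983), 261--313.

\bibitem[Ri]{Ri} L. Rifford, \emph{Closing geodesics in $C^1$ topology}, J. Differential Geom. 91 (2012), 361--381.

\bibitem[Wh]{Wh} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991), 161--200.

\end{thebibliography}

\end{document}
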